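# Unknotted barbell diffeomorphisms are classified by theta graphs, up to 2-torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to 2-torsion, the group generated by unknotted barbell diffeomorphisms of every 4-dimensional 1-handlebody, both smoothly and topologically. The classification comes from an invariant of homeomorphisms that needs no choice of 3-ball. In every genus at least two, we find a single barbell that topologically knots all essential 3-balls. The classification extends to many aspherical 4-manifolds, including all closed hyperbolic ones.

## 1. Introduction

Manifolds are connected and oriented. For a compact 4-manifold $Y$, put $\mathrm{Mod}(Y)=\pi_0\mathrm{Diff}(Y,\partial)$ and $\mathrm{Mod}^{\rm top}(Y)=\pi_0\mathrm{Homeo}(Y,\partial)$. Let $V_m=\natural_m S^1\times D^3$, with free fundamental group $F_m$. Both groups are abelian for $V_m$, since it is the product of a 3-manifold with an interval.

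A *barbell* $(B,\gamma,R)$ consists of two disjoint oriented 2-spheres with trivial normal bundles (the cuffs) and an arc from $B$ to $R$ (the bar). It determines the Budney–Gabai mapping class $\beta(B,\gamma,R)$. We call it *unknotted* if its cuffs bound disjoint 3-balls. These are the barbells described by words in [N1]. They generate a subgroup $\mathcal B(Y)\subset \mathrm{Mod}(Y)$.

### Known results

- Budney–Gabai [BG1] and Watanabe [W] proved that $\mathrm{Mod}(V_1)$ has infinite rank. Budney–Gabai [BG2] proved topological infinite generation for $V_1$ and for closed hyperbolic 4-manifolds.
- Lin–Xie–Zhang proved that the image of $\mathrm{Mod}(V_1)$ in $\mathrm{Mod}^{\rm top}(V_m)$ has infinite rank [LXZ1]. They also proved infinite rank for the product of an interval with any compact 3-manifold with infinite fundamental group [LXZ2].
- Niu [N1] defined a smooth invariant $(W_3)_m$, depending on a 3-ball. With it, Niu showed that $\mathrm{Mod}(V_2)/\mathrm{Mod}(V_1)^2$ has infinite rank and that $V_2$ contains infinitely many smoothly non-isotopic separating 3-balls.
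- Related spheres and Brunnian balls in unlink exteriors appear in [T, N2, KNT]. Cha [C] finds $\mathbb Z^\infty$ factors for manifolds containing a disk with a dual sphere in the boundary. None of these manifolds is aspherical.
- Kosanović [K] expressed Watanabe's theta classes as unknotted barbells. The group $\mathcal B(S^4)$ has order at most two [GH, K].

For $V_m$ with $m\ge1$, these works detect particular independent families. We determine all relations, up to 2-torsion.

### New results

For a group $\pi$, let $\mathcal A(\pi)$ be the abelian group generated by *thetas* $[g_1,g_2,g_3]$, with $g_i\in\pi$, subject to
$$[pg_1q,pg_2q,pg_3q]=[g_1,g_2,g_3]=[g_1^{-1},g_2^{-1},g_3^{-1}]=\operatorname{sgn}(\sigma)[g_{\sigma1},g_{\sigma2},g_{\sigma3}]$$
for $p,q\in\pi$ and $\sigma\in S_3$. Each equivalence class of triples contributes a summand $\mathbb Z$ or $\mathbb Z/2$. Put $\bar{\mathcal A}(\pi)=\mathcal A(\pi)/\text{torsion}$. Section 2 constructs a surjection $\theta:\mathcal A(\pi_1Y)\to\mathcal B(Y)$ for every compact smooth $Y$.

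**Theorem A.** For every $m\ge1$ there is a homomorphism
$$\Theta:\mathrm{Mod}^{\rm top}(V_m)\to\bar{\mathcal A}(F_m),$$
natural for orientation-preserving embeddings, with $\Theta(\theta(z))=12z$. Consequently:

1. For $f\in\mathcal B(V_m)$, the following are equivalent: $\Theta(f)=0$; $f$ has finite order in $\mathrm{Mod}^{\rm top}(V_m)$; $f^2$ is smoothly isotopic to the identity.
2. $\mathcal B(V_m)/\text{torsion}\cong\bar{\mathcal A}(F_m)$. A basis consists of the thetas, up to equivalence, other than $[g,1,g]$ and $[g,1,g^{-1}]$.
3. After inverting $6$, this group is a natural direct summand of both $\mathrm{Mod}(V_m)$ and $\mathrm{Mod}^{\rm top}(V_m)$.

Together with the formulas of Section 2, this decides every linear independence question for unknotted barbells in $V_m$, including the one at the end of [N1, §4.3].

A properly embedded locally flat 3-ball in $V_m$ is *essential* if it is nonseparating or if neither side is simply connected. It may be knotted. Let $\mathcal R\subset\mathrm{Mod}^{\rm top}(V_m)$ be generated by all homeomorphisms that preserve some essential ball and all homeomorphisms supported in some embedded $S^1\times D^3$. Call a theta *filling* if $\langle g_1g_2^{-1},g_2g_3^{-1}\rangle$ is noncyclic and lies in no proper free factor.

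**Theorem B.** Let $m\geq2$. There are infinitely many inequivalent filling thetas, and their images under $\theta$ are linearly independent in $\mathrm{Mod}^{\rm top}(V_m)/\mathcal R$. If $f$ is any one of these barbell diffeomorphisms and $D$ is any essential ball, then the balls $f^n(D)$, $n\in\mathbb Z$, are pairwise distinct up to topological ambient isotopy rel boundary.

For $m=2$, the group $\mathcal R$ contains the image of $\mathrm{Mod}(V_1)^2$. So Theorem B implies Niu's results on that quotient and on separating balls.

For $g\in\pi$ with centralizer $Z(g)$, put $\nu(g)=\dim H_3(Z(g);\mathbb Q)+\dim H_4(Z(g);\mathbb Q)$.

**Theorem C.** Let $Y$ be a compact smooth aspherical 4-manifold, possibly closed, with fundamental group $\pi$.

1. If $\nu(g)=0$ for all $g\ne1$, then $\theta$ identifies $\bar{\mathcal A}(\pi)$ with the quotient by torsion of both $\mathcal B(Y)$ and its image in $\mathrm{Mod}^{\rm top}(Y)$.
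2. If $\sup_{n\geq1}\nu(g^n)<\infty$ for some $g\neq1$, then this image has infinite rank.

Part 1 applies whenever $\pi$ is word-hyperbolic or has cohomological dimension at most two. Part 2 also covers products of closed aspherical surfaces and all nontrivial virtually polycyclic $\pi$. No novelty is claimed for $T^4$; compare [T4].

We do not determine which elements of order two survive, and we do not claim that $\mathcal B(V_m)=\mathrm{Mod}(V_m)$.

**Credit for ideas.** The invariant is a topological version, with group ring coefficients, of the triple intersection invariants of Kontsevich, Marché, Lescop and Watanabe; see [W, OW]. The localization in Section 4 is modelled on Kuperberg–Thurston [KT]. Formulas like Lemma 2.2 appear in [K], and at the level of $W_3$ in [BG1, N1]. No calculation of $W_3$ is used here.

## 2. Relations among barbells

We use the following result of Liu [L, Theorem 1.2 and its corollaries], which refines work of Budney–Gabai.

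> Let $H\cong\natural_kS^2\times D^2$. There is a natural homomorphism $\tau:\wedge^2H_2(H)\to\mathrm{Mod}(H)$ giving an isomorphism $\mathrm{Mod}(H)\cong\mathrm{Mod}(D^4)\times\wedge^2H_2(H)$. The class $\tau(a\wedge b)$ becomes trivial under the standard embedding $H\subset D^4$. Its variation $H_2(H,\partial)\to H_2(H)$, given by $z\mapsto f(z)-z$, is $z\mapsto(a\cdot z)b-(b\cdot z)a$. In a regular neighbourhood of a barbell, $\beta(B,\gamma,R)=\tau([B]\wedge[R])$.

So a class that dies in $D^4$ is determined by its variation. Also, reversing a cuff or exchanging the cuffs inverts $\beta$. By construction [BG1, §5], $\beta$ is trivial when $B$ bounds a 3-ball whose interior misses the barbell. By symmetry the same holds for $R$.

**Lemma 2.1.** Let $H\cong\natural_kS^2\times D^2$ lie in $Y$, disjoint from a sphere $R$ with trivial normal bundle. Join $\partial H$ to $R$ by an arc $a$. Consider barbells $(B,\gamma,R)$ with $B\subset H$, whose bar is an arc in $H$ followed by $a$. Then $\beta(B,\gamma,R)$ depends only on $[B]\in H_2(H)$, and does so additively.

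*Proof.* A regular neighbourhood $H'$ of $H\cup a\cup R$ is $\natural_{k+1}S^2\times D^2$. Under its standard embedding in $D^4$, the sphere $R$ bounds a ball whose interior misses the barbell. So $\beta$ dies in $D^4$. Its variation then shows that it equals $\tau([B]\wedge[R])$ in $\mathrm{Mod}(H')$. ∎

Fix disjoint oriented 3-balls $D_B,D_R$ in a base 4-ball of $Y$, and put $\pi=\pi_1Y$. Every unknotted barbell is isotopic to one with cuffs $\partial D_B,\partial D_R$. Its bar gives a word $w\in\pi*\langle\mathsf b,\mathsf r\rangle$, where $\mathsf b^{\pm1},\mathsf r^{\pm1}$ record crossings of $D_B,D_R$. Homotopic arcs in a 4-manifold are isotopic, so $w$ determines the class $\beta(w)$.

All these classes come from one embedded 1-handlebody carrying $\pi$. Hence $\mathcal B(Y)$ is abelian, and we write it additively.

Turning over either ball, or exchanging the balls, gives
$$\beta(w(\mathsf b^{-1},\mathsf r))=\beta(w(\mathsf b,\mathsf r^{-1}))=\beta(w(\mathsf r,\mathsf b)^{-1})=-\beta(w).\tag{1}$$
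Dragging a small 4-ball containing $D_B$ around a loop $u\in\pi*\langle\mathsf r\rangle$, or one containing $D_R$ around $v\in\pi*\langle\mathsf b\rangle$, gives
$$\beta(w)=\beta\big(u^{-1}\,w(u\mathsf bu^{-1},\mathsf r)\big)=\beta\big(w(\mathsf b,v\mathsf rv^{-1})\,v\big).\tag{2}$$

**Lemma 2.2.** We have $\beta(w)=\sum\epsilon\epsilon'\beta(w')$. The sum runs over pairs consisting of one letter $\mathsf b^\epsilon$ and one letter $\mathsf r^{\epsilon'}$ of $w$, with $\epsilon,\epsilon'=\pm1$. The word $w'$ is obtained by replacing this pair by $\mathsf b,\mathsf r$ and deleting all other letters $\mathsf b^{\pm1},\mathsf r^{\pm1}$.

*Proof.* Remove from $D_B$ small balls $D_i$ around its intersections with the bar, and let $H$ be a thin neighbourhood of the remainder. Then $[\partial D_B]=\sum[\partial D_i]$ in $H_2(H)$. Apply Lemma 2.1. The barbell with cuff $\partial D_i$ retains only the $i$th letter $\mathsf b^{\pm1}$. Repeat for $D_R$ and use (1). ∎

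**Proposition 2.3.** The formula $\theta(g_1,g_2,g_3)=\beta(g_1\mathsf rg_2^{-1}\mathsf bg_3)$ defines a surjection $\theta:\mathcal A(\pi)\to\mathcal B(Y)$, natural for orientation-preserving embeddings.

*Proof.* Relation (2) with $u,v\in\pi$ gives invariance under left and right multiplication. Relation (1) gives
$$\theta(g_1,g_2,g_3)=-\theta(g_3^{-1},g_2^{-1},g_1^{-1}).\tag{3}$$
Apply (2) to $a\mathsf{br}c$, once with $u=\mathsf r$ and once with $v=\mathsf b^{-1}$. By Lemma 2.2,
$$\begin{aligned}\beta(a\mathsf{br}c)&=\beta(\mathsf r^{-1}a\mathsf{rb}c)=\theta(a,1,c)-\theta(1,a^{-1},c),\\ \beta(a\mathsf{br}c)&=\beta(a\mathsf{rb}c\mathsf b^{-1})=\theta(a,1,c)-\theta(a,c^{-1},1).\end{aligned}\tag{4}$$
Taking $a=g_2^{-1}g_1$ and $c=g_1^{-1}g_3$ yields $\theta(g_1,g_2,g_3)=\theta(g_2^{-1},g_3^{-1},g_1^{-1})$. The square of this operation is a cyclic permutation, and its cube is inversion. Together with (3), this gives all the relations of $\mathcal A(\pi)$.

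For surjectivity, Lemma 2.2 leaves only the words $a\mathsf bg\mathsf rc$ to consider. Taking $v=g^{-1}$ in (2) reduces them to (4). Naturality is immediate. ∎

For example, Niu's barbell $t\mathsf bt\mathsf ru^k$ in $V_2$ equals $-\theta[1,t,u^k]-\theta[1,t^{-1},u^k]$.

## 3. The invariant

### 3.1 Admissible cochains

Let $M$ be a topological 4-manifold without boundary, with universal cover $X$ and fundamental group $\pi$. Put $P=M\times M$, with diagonal $\Delta$. Put $\Gamma=\pi\times\pi$, and regard $\pi$ as its diagonal subgroup. We identify $\Gamma$-modules with local systems on $P$.

A *datum* consists of:

- a $\Gamma$-module $A$, a $\pi$-submodule $L\subset A$, and a $\pi$-fixed element $e\in L$;
- an abelian group $T$ and a $\Gamma$-invariant trilinear map $\langle\ ,\ ,\ \rangle:A^3\to T$ vanishing on $L^3$.

The *standard datum* is $A=\mathbb Z\pi$ with $(p,q)k=pkq^{-1}$, together with $L=\mathbb Z\cdot1$, $e=1$, $T=\bar{\mathcal A}(\pi)$ and $\langle a,b,c\rangle=[a,b,c]$.

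An $A$-valued cochain means a section of $\mathcal S^*\otimes A$, where $\mathcal S^*$ is the sheaf of integral Alexander–Spanier cochains. This is a fine resolution, with cup products and with pullbacks under continuous maps.

Let $\mathcal K^*$ be the complex of *admissible* cochains: $A$-valued cochains on $P-\Delta$ that are $L$-valued near $\Delta$. Let $\mathcal K_c^*$ consist of those vanishing outside a compact subset of $P$. For admissible $u,v,w$, the product $\langle u,v,w\rangle$ vanishes near $\Delta$. It therefore extends by zero to a $T$-valued cochain on $P$. This is why no smooth structure is needed.

Admissible cochains form a complex of fine sheaves on $P$. Locally, the complement of $\Delta$ has the homotopy type of $S^3$. So the cohomology sheaves are $A_L=\ker(A\to(A/L)|_\Delta)$ in degree $0$, and $L$, supported on $\Delta$, in degree $3$. We obtain exact sequences
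$$H^k(P;A_L)\to H^k(\mathcal K)\xrightarrow{\rm res}H^{k-3}(M;L)\to H^{k+1}(P;A_L),\tag{5}$$
$$H^{k-1}(M;A/L)\to H^k(P;A_L)\to H^k(P;A),\tag{6}$$
and likewise with compact supports.

A *propagator* is an admissible 3-cocycle $\omega$ with residue $e$. A *structure* is a pair $s=(\omega,\eta)$, where $\omega$ is a propagator and $\eta$ is a $T$-valued cochain on $P$ with $d\eta=\langle\omega,\omega,\omega\rangle$. Such an $\eta$ exists because $H^9(P;T)=0$.

Suppose $s,s'$ agree outside a compact set and $\omega'-\omega=d\xi$ with $\xi\in\mathcal K_c^2$. Put
$$\delta(s,s';\xi)=\int_P\Big(\langle\xi,\omega,\omega\rangle-\langle\omega',\xi,\omega\rangle+\langle\omega',\omega',\xi\rangle+\eta-\eta'\Big)\in T.\tag{7}$$
The integrand is a compactly supported 8-cocycle, evaluated on the fundamental class.

Call a $\Gamma$-equivariant self-map $G$ of $X\times X$ *isovariant* if $G^{-1}(\Delta_X)=\Delta_X$, where $\Delta_X$ is the diagonal. Such a map descends to $P$ and pulls back admissible cochains. Write $G\simeq G'$ if there is a homotopy through isovariant maps that is stationary outside a compact subset of $P$.

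**Lemma 3.1.**

(a) $\delta(s,s';\xi)+\delta(s',s'';\xi')=\delta(s,s'';\xi+\xi')$.

(b) Adding a cocycle $\zeta\in\mathcal K_c^2$ to $\xi$ adds
$$\kappa[\zeta]=\int_P\big(\langle\zeta,\omega,\omega\rangle-\langle\omega,\zeta,\omega\rangle+\langle\omega,\omega,\zeta\rangle\big),$$
which defines a homomorphism $\kappa:H^2(\mathcal K_c)\to T$.

(c) If $G_0\simeq G_1$, then $\delta(G_0^*s,G_1^*s;\xi)=0$ for some $\xi$.

*Proof.* (a) The integrand on the right minus the two on the left is
$$d\big(-\langle\xi',\xi,\omega\rangle+\langle\xi',\omega',\xi\rangle-\langle\omega'',\xi',\xi\rangle\big).$$

(b) This follows from the Leibniz rule and $[\omega']=[\omega]$.

(c) Form the same complexes on $P\times I$. By (5) and (6), restriction to $P\times0$ is a split surjective quasi-isomorphism on $\mathcal K_c$. For the homotopy $G$ we therefore have $G^*\omega-G_0^*\omega=d\Xi$, with $\Xi$ compactly supported and zero on $P\times0$. The integrand of (7) is now a compactly supported cocycle on $P\times I$. Its integrals at the two ends agree, and it vanishes at the initial end. ∎

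### 3.2 The maps attached to a homeomorphism

Let $Y$ be a compact aspherical topological 4-manifold, and let $M$ be $Y$ with an open exterior collar. Let $\mathcal E$ be the monoid of $\pi$-equivariant self-maps of $\tilde Y$ fixing $\partial\tilde Y$, extended by the identity to $X$. It is a space of sections, rel boundary, of a bundle with contractible fibre. Hence it is weakly contractible. Let $\mathcal H(Y)\subset\mathcal E$ be its group of homeomorphisms.

Choose $t:M\to[0,1]$ equal to $0$ on $Y$ and to $1$ outside a compact set. For a path $c$ in $\mathcal E$ with $c_0\in\mathcal H(Y)$, define
$$G_c(x,y)=\big(c_{t(y)}(x),\,c_{t(x)}(y)\big).$$
If both points lie in $\tilde Y$, this is $c_0\times c_0$. If neither does, it is the identity. If exactly one does, that point stays in $\tilde Y$ and the other is fixed. So $G_c$ is isovariant and preserves residues. It has the following properties.

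- $G_cG_{c'}=G_{cc'}$, where paths are multiplied pointwise.
- If $c_1=c_1'$ and $c_0,c_0'$ lie in one path component of $\mathcal H(Y)$, then $G_c\simeq G_{c'}$. This holds because $\mathcal E$ is simply connected.
- Changing $t$ changes $G_c$ by $\simeq$, by linear interpolation.

We also need **localization**. Suppose $c$ ends at the identity and is induced from a compact aspherical $V\subset Y$ with an open collar enlargement $M'\subset Y$. The verification above only needs $t$ to vanish on $V$. Up to $\simeq$, we may therefore take $1-t$ compactly supported in $M'$. Then $G_c$ is the corresponding map of $M'\times M'$, extended by the identity.

### 3.3 Definition of $\Theta$

Suppose now that $Y$ is homotopy equivalent to a graph. With any local coefficients, $H^k(M)=0$ for $k\ge2$ and $H^k(P)=0$ for $k\ge3$. By duality, $H_c^k(M)=0$ for $k\le2$ and $H_c^k(P)=0$ for $k\le5$. So (5) and (6) give
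$$H^3(\mathcal K)\cong H^0(M;L),\qquad H^k(\mathcal K_c)=0\quad(k\le3).$$
Thus propagators exist and are unique up to coboundaries. Also $\delta(s,s')$ is defined, independently of $\xi$, whenever $s,s'$ agree outside a compact set.

Duality also gives $H_k(Y,\partial Y;\mathbb Z\pi)=0$ for $k\le1$. So $\partial\tilde Y$ is nonempty and connected, and each $f\in\mathrm{Homeo}(Y,\partial)$ has a unique lift in $\mathcal H(Y)$. Choose a path $c$ from this lift to the identity, and set
$$\Theta(f)=\delta(s,G_c^*s).$$

**Proposition 3.2.** This defines a homomorphism $\Theta:\mathrm{Mod}^{\rm top}(Y)\to T$, natural for maps of data. For standard data, it is natural for orientation-preserving embeddings between compact 4-manifolds homotopy equivalent to graphs.

*Proof.* Lemma 3.1(a),(c) gives independence of $c$ and $t$, and invariance under isotopy.

Two choices of $\eta$ differ by a coboundary $d\epsilon$, since $H^8(P;T)=0$. This changes the integrand by $d(\epsilon-G_c^*\epsilon)$, which integrates to zero.

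Two propagators $\omega$ and $\omega+d\lambda$ are the ends of the cocycle $\omega+d(\chi\lambda)$ on $P\times I$, where $\chi$ is a 0-cochain on $I$ equal to $0$ near $0$ and to $1$ near $1$. Choose $\eta$ and $\xi$ on $P\times I$. The integrals (7) at the two ends agree. So $\Theta$ is independent of $s$.

It follows that
$$\Theta(ff')=\delta(s,G_c^*s)+\delta(G_c^*s,G_{c'}^*G_c^*s)=\Theta(f)+\Theta(f').$$

A map of data carries structures to structures and respects (7). For an embedding $V\to Y$, first shrink $V$ along a collar and then localize. A structure for $Y$ restricts to $M'\times M'$, and a compactly supported $\xi$ there extends by zero. The restricted datum receives the evident map from the standard datum of $V$. This proves naturality. ∎

For smooth maps, we may compute $\Theta\otimes\mathbb R$ with differential forms and $\eta=0$. Indeed, the construction works for each of the multiplicative fine resolutions in $\mathcal S^*\to\mathcal S^*\otimes\Omega^*\leftarrow\Omega^*$, and both arrows respect (7).

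## 4. The value on a theta

**Proposition 4.1.** For $V=V_2$ with $\pi=\langle g,h\rangle$, we have $\Theta(\theta[1,g,h])=\pm12[1,g,h]$.

The target is torsion-free, so we use real forms.

### A convenient barbell

Thicken $D_B,D_R$ to disjoint slabs $D_B\times[-1,1]$ and $D_R\times[-1,1]$. Put $B_s=\partial D_B\times s$ and $R_s=\partial D_R\times s$.

Join $B_{-1}$ to $B_1$ by an arc with word $g\mathsf rg^{-1}$. Choose it so that its interior avoids the first slab and crosses the second once, along a fibre over $\operatorname{int}D_R$. Attach a thin 3-dimensional 1-handle along this arc to $\partial D_B\times[-1,1]$, orientably. The result $\Sigma_B$ is a punctured $S^1\times S^2$. Let $\ell_B$ be its core circle.

Construct a disjoint $\Sigma_R$, with core circle $\ell_R$, from an arc running from $R_1$ to $R_{-1}$ with word $h^{-1}\mathsf bh$. Put $B=\partial\Sigma_B$ and $R=\partial\Sigma_R$. Let $\gamma$ join $B_1$ to $R_1$ in the base ball, avoiding the slabs and handles.

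In a neighbourhood of $B_{\pm1}$ and their connecting arc, we have $[B]=[B_1]-[B_{-1}]$, and likewise for $R$. Lemma 2.1 expresses $\beta=\beta(B,\gamma,R)$ as a signed sum of four unknotted barbells. Three of their words lack $\mathsf b$ or $\mathsf r$, so those terms vanish. Hence
$$\beta=\beta(g\mathsf rg^{-1}h^{-1}\mathsf bh)=\theta[g,hg,h]=\theta[h^{-1},1,g^{-1}]=\theta[1,g,h].$$

Let $W_0\subset W_1\subset W_2$ be regular neighbourhoods of $\Sigma_B\cup\gamma\cup\Sigma_R$, each in the interior of the next. We take $W_2$ to consist of $\Sigma_B^+\times I$ and $\Sigma_R^+\times I$, joined by a 1-handle along $\gamma$, where $+$ denotes an added collar. Represent $\beta$ with support in a thin neighbourhood $N\subset\operatorname{int}W_0$ of its barbell. The inclusion $W_2\to V$ is trivial on $\pi_1$, so we identify $W_2$ with a lift to $X$.

Choose closed forms $u_1,u_2$ of degrees $1,2$, compactly supported in $\operatorname{int}\Sigma_B$, with $\int_{\ell_B}u_1=\int_{B_0}u_2=1$. Then $\int_{\Sigma_B}u_1u_2=\pm1$. Pull them back to $\Sigma_B^+\times I$ and extend by zero over $W_2$. Define $v_1,v_2$ similarly from $\Sigma_R$. We may assume that all four vanish on $N$. Together with $1$, they represent a basis of $H^*(W_j)$ for each $j$.

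### Normalizing the propagator

Write a propagator upstairs as $\omega=\sum_{k\in\pi}\omega_k\,k$, and put $\omega^\circ=\sum_{k\ne1}\omega_k\,k$. Equivariance says that $\omega_k(x,y)=\omega_1(x,ky)$. By admissibility, $\omega_1$ extends to a closed form on $X\times X-\Delta_X$ with residue $1$. Since $X$ is contractible, $\omega_1$ computes linking numbers up to sign.

Let $\mathrm{sw}$ exchange the two factors, and put $\iota\omega=\sum(\mathrm{sw}^*\omega_k)k^{-1}$. The map $\mathrm{sw}$ preserves the orientation of $P$. It also preserves residues, because the antipodal map of $S^3$ has degree one. By averaging, we may start with an $\iota$-invariant propagator. Put $\Phi=\beta\times\beta$.

**Step 1: normalization at infinity.** The inclusion $W_2\to V$ is null-homotopic. Choose a smooth path $q$ in $\mathcal E$ from the identity to a map $q_1$ that is constant on $W_2$. Let $\varpi$ be the pullback of our propagator by $G_q$. For $x\in W_2$ and $y$ outside a compact set, $\varpi$ is pulled back from the second factor.

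Let $c$ be a smooth path from $\beta$ to the identity. The paths $qc$ and $q\beta$ both run from $\beta$ to $q_1=q_1\beta$. So $G_qG_c\simeq G_q\Phi$, and Lemma 3.1 gives $\Theta(\beta)=\delta(\varpi,\Phi^*\varpi)$.

If $\omega$ agrees with $\varpi$ outside a compact set, then $\delta(\Phi^*\varpi,\Phi^*\omega)=\delta(\varpi,\omega)$ by change of variables. Hence, for every such propagator,
$$\Theta(\beta)=\delta(\omega,\Phi^*\omega).\tag{8}$$
We start with $\omega=\varpi$ and make two compactly supported, $\iota$-invariant modifications.

**Step 2: normalization on $W_2\times W_2$.** Here $\omega^\circ$ is smooth and vanishes near the diagonal. Its class in $H^3(W_2\times W_2,\Delta)$ is determined by its absolute periods, because $H^2(W_2\times W_2)$ surjects onto the second cohomology of the diagonal.

These periods are linking numbers. For $k\neq1$, counting crossings with translates of $D_B$ and $D_R$ gives
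$$\operatorname{lk}(\ell_B,kR_0)=\pm\delta_{k,g},\qquad\operatorname{lk}(B_0,k\ell_R)=\pm\delta_{k,h},\qquad\operatorname{lk}(\ell_B,kB_0)=\operatorname{lk}(\ell_R,kR_0)=0.$$
The remaining periods follow from $\iota$-invariance. Subtracting the differential of an $\iota$-invariant, compactly supported form that vanishes near $\Delta$, we arrange
$$\omega^\circ=\psi+\iota\psi\ \text{ on }W_2\times W_2,\qquad\psi=\pm(u_1\times v_2)\,g\pm(u_2\times v_1)\,h.\tag{9}$$

**Step 3: normalization on $N\times(M-W_1)$.** Let $\Pi$ be a chain projection of $\Omega^*(W_0)$ onto the span of $1,u_i,v_i$, given by integration over dual cycles. Hodge theory provides a continuous operator $K$ with $dK+Kd=1-\Pi$. Replacing $K$ by $K(1-\Pi)$, assume that $K\Pi=0$.

Apply these operators in the first variable on $W_0\times(M-W_0)$. With $\lambda=K\omega$, we have $\omega-d\lambda=\Pi\omega$. By Step 1, $\lambda$ vanishes for $y$ outside a compact subset of $M$. By (9), $\lambda^\circ$ vanishes for $y\in W_2$.

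Choose a cutoff $\chi_1$ supported in $\operatorname{int}W_0$ and equal to $1$ near $N$. Choose $\chi_2$ vanishing near $W_0$ and equal to $1$ near $M-\operatorname{int}W_1$. Subtract $d(1+\iota)(\chi_1(x)\chi_2(y)\lambda)$ from $\omega$. This preserves (9). Since $u_i,v_i$ vanish on $N$, the new $\omega$ is pulled back from the second factor on $N\times(M-W_1)$. The symmetric statement holds on $(M-W_1)\times N$.

### Evaluation

The form $\Phi^*\omega-\omega$ is now supported in $(N\times W_1)\cup(W_1\times N)$. The form (9) is $\Phi$-invariant, so $\Phi^*\omega-\omega=\alpha\cdot1$ for a real closed form $\alpha$.

Put $U=\operatorname{int}W_2$, which is homotopy equivalent to a 2-complex. Then $H_c^3(U\times U)=H_5(U\times U)=0$ and $H_c^0(U)=0$. Apply (5) with compact supports to $U$, with $A=L=\mathbb R$. We get $\alpha=d\xi$, where $\xi$ is defined off the diagonal and vanishes outside a compact subset of $U\times U$. By averaging, assume $\mathrm{sw}^*\xi=\xi$.

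Use $\xi\cdot1$ in (8). Thetas with a repeated entry vanish in $\bar{\mathcal A}(\pi)$, and the three terms of (7) are equal. The forms $\psi$ and $\iota\psi$ have disjoint supports, and they contribute equally because $[1,g^{-1},h^{-1}]=[1,g,h]$. Therefore
$$\Theta(\beta)=3\sum_{a,b\ne1}[1,a,b]\int\xi\,\omega_a\omega_b=\pm12\,[1,g,h]\int\xi\wedge(u_1u_2\times v_1v_2).\tag{10}$$

Take $p\in\Sigma_B$ and $p'\in\Sigma_R$ outside thin boundary collars. Near $(p\times I)\times(p'\times I)$ the form $\xi$ is closed, and it vanishes near the edges of this square. Its integral over the square is therefore independent of $p,p'$. By Fubini, this is the last integral in (10), up to sign.

Join $p$ to $\partial\Sigma_B^+$ by an arc crossing $B$ once, away from the bar. Its product with $I$ is a disk $E_B$ that meets $B$ once and misses $R$. Its boundary consists of $p\times I$ and an arc in $\partial W_2$. Define $E_R$ similarly. By Stokes' theorem and the variation formula, the integral over the square is, up to sign,
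$$\int_{\partial E_B\times\partial E_R}\xi=\int_{E_B\times\partial E_R}\alpha=\int_{(\beta E_B-E_B)\times\partial E_R}\omega_1=\pm\operatorname{lk}(R,\partial E_R)=\pm1.$$
This proves Proposition 4.1. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** Every homomorphism $F_2\to F_m$ is induced by an orientation-preserving embedding $V_2\to V_m$, and every theta has the form $[1,g,h]$. Propositions 2.3, 3.2 and 4.1 give $\Theta\theta(z)=\pm12z$, with one universal sign. We absorb this sign into $\Theta$.

The torsion of $\mathcal A(F_m)$ has exponent two and $\theta$ is onto. This gives (1), (3) and the isomorphism in (2).

It remains to identify the torsion thetas. These are the ones with an odd symmetry. After reordering and translating, such a theta is $[a,1,b]$, where some $u$ conjugates $(a,b)$ to $(b,a)$ or to $(b^{-1},a^{-1})$. In either case $u^2$ commutes with $a$. Roots in a free group are unique, so $u$ commutes with $a$. Hence $b=a^{\pm1}$. Conversely, these thetas do have odd symmetries. ∎

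**Proof of Theorem B.** Suppose $f$ preserves an essential ball $D$. By the Alexander trick in $D$ and uniqueness of collars, we may isotope $f$ to be the identity near $D$. It is then a product of homeomorphisms supported in the pieces obtained by cutting along $D$.

By van Kampen, the groups of these pieces are proper free factors. By Mayer–Vietoris in the universal cover, the pieces are aspherical. So they are homotopy equivalent to graphs, and naturality shows that $\Theta(f)$ is a combination of non-filling thetas. The same holds for $f$ supported in an embedded $S^1\times D^3$.

Filling thetas are noncyclic, so they belong to the basis in Theorem A. Their coefficients in $\Theta$ vanish on $\mathcal R$. Independence now follows from $\Theta\theta=12$.

To exhibit infinitely many, let $x_1,\dots,x_m$ be a basis of $F_m$ and put $w=x_1^2\cdots x_m^2$. If $w$ lay in a proper free factor, then $F_m/\langle\!\langle w\rangle\!\rangle$ would have a free factor $\mathbb Z$. This is impossible, since that quotient is a one-ended surface group. So $[1,w,x_1^k]$ is filling for every $k\ge1$. These thetas are distinguished by the homology classes of the elements $g_ig_j^{-1}$.

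Finally, an ambient isotopy rel boundary from $f^a(D)$ to $f^b(D)$ would put $f^{a-b}$ in $\mathcal R$. For the barbell of a filling theta, this forces $a=b$. ∎

## 6. Aspherical manifolds

Let $Y$ be as in Theorem C, with $M,P,X,\Gamma$ as in Section 3. We work over $\mathbb Q$ and put $A=\mathbb Q\pi$. With any coefficients, the homology of $\pi$ vanishes above degree $4$ and that of $\Gamma$ vanishes above degree $8$. By Shapiro's lemma, $H_*(\Gamma;A)=H_*(\pi)$.

Let $O\subset\pi-\{1\}$ be closed under conjugation and inversion. Let $\mathcal A_O$ be the quotient of $\mathcal A(\pi)\otimes\mathbb Q$ by all thetas with $g_ig_j^{-1}\notin O$ for some $i\neq j$. Put $n_k=\sum\dim H_k(Z(g))$, summed over the conjugacy classes in $O$. Let $r\le4$ be the rank of the centre of $\pi$ if $Y$ is closed, and let $r=0$ otherwise.

**Proposition 6.1.** The image in $\mathcal A_O$ of $\ker(\mathcal A(\pi)\to\mathrm{Mod}^{\rm top}(Y))$ has rank at most $r+n_3+n_4$.

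*Proof.* An $A$-valued propagator need not exist. We enlarge $A$ until one does, and bound the information lost.

**Step 1: a tautological propagator.** Let $C\subset X\times X$ be the preimage of $P-\Delta$. Let $U$ be a tubular neighbourhood of $\Delta$, and let $C_0\subset C$ be the lift of $U-\Delta$ surrounding $\Delta_X$. By the Thom isomorphism, the reduced homology of $C$ is $A$, concentrated in degree $3$. That of $C_0$ is $\mathbb Q\cdot1\subset A$.

Write $S_*$ for singular chains, and put
$$\hat A=S_3(C)/\partial S_4(C),\qquad L=S_3(C_0)/\partial S_4(C_0).$$
Let $J\supset J_0$ be the modules of 2-cycles of $C$ and $C_0$. There are compatible exact sequences
$$0\to A\to\hat A\to J\to0,\qquad0\to\mathbb Q\cdot1\to L\to J_0\to0.$$
In particular $L\subset\hat A$.

The cocycle $\sigma\mapsto[\sigma]$ defines a class in $H^3(P-\Delta;\hat A)$ whose image in $H^3(U-\Delta;\hat A/L)$ is zero. Take an Alexander–Spanier representative. Lift a primitive of its reduction modulo $L$ on $U-\Delta$, cut it off, and subtract its coboundary. The result is a propagator $\omega$ for $(\hat A,L,1)$.

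The sequence $0\to J\to S_2(C)\to S_1(C)\to S_0(C)\to\mathbb Q\to0$ is exact, with free chain modules. For any module $Q$, dimension shifting gives
$$H_k(J\otimes Q)=H_{k+3}(Q)\quad(k\ge1),\qquad\ker\big(H_0(J\otimes Q)\to H_0(S_2(C)\otimes Q)\big)=H_3(Q).\tag{11}$$
This holds over $\Gamma$ and over $\pi$. It also holds for $J_0$ and $C_0$ over $\pi$.

**Step 2: the target.** Let $I_O\subset\wedge^2A$ be spanned by the $p\wedge q$ with $pq^{-1}\notin O$. Put $E=\wedge^3\hat A/(I_O\wedge\hat A)$. This module has a filtration with successive quotients
$$E_0=\wedge^3A/(I_O\wedge A),\quad E_1=(\wedge^2A/I_O)\otimes J,\quad E_2=A\otimes\wedge^2J,\quad E_3=\wedge^3J.$$
Exterior powers are natural summands of tensor powers. So (11) gives $H_1(\Gamma;E_2)=H_1(\Gamma;E_3)=0$ and $H_1(\Gamma;E_1)=H_4(\Gamma;\wedge^2A/I_O)$.

The module $\wedge^2A/I_O$ is a summand of the permutation module on pairs $(p,q)$ with $pq^{-1}\in O$. The orbits of such pairs correspond to conjugacy classes in $O$, with stabilizers $Z(g)$. Shapiro's lemma therefore gives
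$$\dim\ker\big((E_0)_\Gamma\to E_\Gamma\big)\le\dim H_1(\Gamma;E/E_0)\le n_4.\tag{12}$$

Let $A_1\subset A$ be spanned by $\pi-O$, and put $L^+=L+A_1$. Let $E'$ be the image of $L^+\wedge L\wedge L$ in $E$. Since $A_1\wedge1\subset I_O$, the induced filtration on $E'$ has only two nonzero quotients:
$$E_2'=A_1\otimes\wedge^2J_0,\qquad E_3'=\wedge^3J_0.$$

We claim that $(E_i')_\pi\to(E_i)_\Gamma$ is injective for $i=2,3$. Let $Q'$ be a $\pi$-submodule of a $\Gamma$-module $Q$, with $H_3(\pi;Q')=0$. By (11), the composite
$$(J_0\otimes Q')_\pi\to S_2(U-\Delta;Q')\subset S_2(P-\Delta;Q)$$
is injective. It factors through $(J\otimes Q)_\Gamma$. Apply this to $J_0\otimes A_1\subset J\otimes A$ and to $J_0\otimes J_0\subset J\otimes J$. In both cases $H_3(\pi;Q')=0$ by (11). Passing to exterior summands proves the claim.

Since $H_1(\Gamma;E_3)=0$, the claim implies that $E'_\pi\to(E/E_0)_\Gamma$ is injective. Put $T=E_\Gamma/\operatorname{im}E'$. The exterior product makes $(\hat A,L,1,T)$ a datum. By (12),
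$$\dim\ker\big((E_0)_\Gamma\to T\big)\le n_4.\tag{13}$$

**Step 3: the indeterminacy.** By duality and (11), $H_c^2(P;\hat A)=H_6(\Gamma;\hat A)=0$. So (5) and (6) show that $H^2(\mathcal K_c)$ is a quotient of
$$H_c^1(M;\hat A/L)=H_3(\pi;\hat A/L).$$

A class coming from $H_c^1(M;L^+/L)$ is represented by $d\lambda$, where $\lambda$ is an $L^+$-valued cochain supported in the neighbourhood of $\Delta$ on which $\omega$ is $L$-valued. The homomorphism $\kappa$ of Lemma 3.1 vanishes on such classes, because we have killed $E'$. Hence $\dim\operatorname{im}\kappa\le\dim H_3(\pi;\hat A/L^+)$.

Now use the exact sequence $0\to A/A_1\to\hat A/L^+\to J/J_0\to0$. By (11), $H_3(\pi;J)=H_2(\pi;J_0)=0$, so $H_3(\pi;J/J_0)=0$. By Shapiro's lemma, $\dim H_3(\pi;A/A_1)=n_3$. Thus
$$\dim\operatorname{im}\kappa\le n_3.\tag{14}$$

**Step 4: conclusion.** Choose a 1-handlebody $V\subset\operatorname{int}Y$ whose group surjects onto $\pi$. Then $\mathcal A(\pi_1V)\to\mathcal A(\pi)$ is onto. Consider
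$$\mathcal A(\pi_1V)\xrightarrow{\theta}\pi_0\mathcal H(V)\to\pi_0\mathcal H(Y)\to\mathrm{Mod}^{\rm top}(Y).$$
An isotopy to the identity lifts to one ending at a central deck transformation, which is trivial if $\partial Y\ne\emptyset$. So the kernel of the last arrow is abelian of rank at most $r$. It remains to show that the elements $z$ dying in $\pi_0\mathcal H(Y)$ span at most $n_3+n_4$ dimensions in $\mathcal A_O$.

For such a $z$, put $f=\theta(z)$, and form $G_c$ localized near $V$. Then $G_c\simeq\mathrm{id}$ on $P$. Extend $\omega$ to a structure $s$. By Lemma 3.1(b),(c), we have $\delta(s,G_c^*s;\xi)\in\operatorname{im}\kappa$ for every choice of $\xi$.

Choose $\xi$ supported near $V\times V$. Then this value is the invariant of $f$ on $V$ for the restricted datum $(\hat A,L,1,T)$. By Proposition 3.2, it is the image of the invariant $\Theta_0(f)\in(E_0)_\Gamma$ for the restricted datum $(A,\mathbb Q\cdot1,1,(E_0)_\Gamma)$.

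By (13) and (14), these elements $\Theta_0(f)$ span at most $n_3+n_4$ dimensions. By Theorem A, the natural map $(E_0)_\Gamma\to\mathcal A_O$ takes $\Theta_0(f)$ to the image of $\pm12z$. ∎

**Proof of Theorem C.** (1) Take $O=\pi-\{1\}$. Then $\mathcal A_O=\mathcal A(\pi)\otimes\mathbb Q$ and $n_3=n_4=0$. If $Y$ is closed, a nontrivial central element $g$ would have $H_4(Z(g))\ne0$. So $r=0$. The kernel of $\mathcal A(\pi)\to\mathrm{Mod}^{\rm top}(Y)$ is therefore torsion. Together with Proposition 2.3, this proves (1).

(2) The group $\pi$ is torsion-free, so $g$ has infinite order. Let $O$ consist of the conjugates of $g^{\pm1},\dots,g^{\pm n}$. By hypothesis, $r+n_3+n_4$ grows at most linearly in $n$.

Consider the thetas $[1,g^i,g^j]$ with $0<2i<j\le n$ and $\gcd(i,j)=1$. Simultaneous conjugation preserves the relations between two powers of $g$, and hence the ratio of their exponents. So any equivalence between triples of distinct powers of $g$ induces an affine equivalence between their exponent triples in $\mathbb Q$.

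The sets $\{0,i,j\}$ above are pairwise affinely inequivalent and have no nontrivial affine symmetries. The corresponding thetas are therefore independent in $\mathcal A_O$. Their number grows quadratically in $n$. By Proposition 6.1, the image of $\mathcal A(\pi)$ in $\mathrm{Mod}^{\rm top}(Y)$ has infinite rank. ∎
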